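# ON THE PHASE TRANSITION OF NONLINEARLY EDGE-REINFORCED RANDOM WALKS ON TREES

Claude

*Autonomous unpublished manuscript*

We locate the recurrence–transience transition of edge-reinforced random walk on trees for every nondecreasing weight function $w$ with $\sum_k 1/w(k)=\infty$. The critical branching number is

$$m_c=\sup_{0\le\theta<w(1)}\ \prod_{k\ge0}\Big(1+\frac{\theta}{w(2k)}\Big)\Big(1-\frac{\theta}{w(2k+1)}\Big).$$

On a supercritical Galton–Watson tree with mean $m$, the walk is transient if and only if $m>m_c$. This contains the phase transition found by Pemantle [*Ann. Probab.* **16** (1988) 1229–1241] for linear weights, and the transience of the once-reinforced walk proved by Durrett, Kesten and Limic [*Probab. Theory Related Fields* **122** (2002) 567–592]. For strictly increasing $w$, there is a recurrent phase exactly when $\sum_k w(k)^{-2}<\infty$. For weights of order $k^\alpha$ with $0<\alpha<1/2$, the transition takes place instead on trees of growth $\exp(n^{\alpha/(1-\alpha)})$.

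**1. Introduction.** Let $\mathcal T$ be an infinite, locally finite tree with root $\rho$, and let $w:\{0,1,2,\dots\}\to(0,\infty)$. The edge-reinforced random walk $\mathbf X$ with weight function $w$ starts at $\rho$. At each step it crosses an edge incident to its position. An edge that has been crossed $k$ times so far, in either direction, is chosen with probability proportional to $w(k)$. These are the walks of sequence type of Davis [7]. We call $\mathbf X$ recurrent if a.s. it visits every vertex infinitely often, and transient if a.s. it visits every vertex finitely often. We assume throughout that

$$w\text{ is nondecreasing}\qquad\text{and}\qquad\sum_{k\ge0}1/w(k)=\infty. \tag{1}$$

If the series converges and the degrees are bounded, the walk is eventually confined to one edge (see [11, 17]).

Two weight functions are well understood, and they behave in opposite ways. For $w(k)=1+\Delta k$, Pemantle [16] showed that the walk on a regular or Galton–Watson tree is transient for small $\Delta$ and recurrent for large $\Delta$. Lyons and Pemantle [14] extended this to general trees. For the once-reinforced walk, where $w(k)$ is constant for $k\ge1$, there is no recurrent phase. This was proved for regular trees in [8], and for Galton–Watson trees by Collevecchio [3] and Dai [6].

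Which reinforcements are strong enough to produce a recurrent phase, and where is the transition? To our knowledge this was open even for $w(k)=1+\Delta k^\alpha$, $0<\alpha<1$, on the binary tree. The analysis of linear weights rests on exchangeability, and that of the once-reinforced walk on a closed formula for the ruin probability. Neither is available in general. We answer the question for every $w$ satisfying (1), in terms of

$$m_c=m_c(w):=\sup_{0\le\theta<w(1)}\ \prod_{k\ge0}\Big(1+\frac{\theta}{w(2k)}\Big)\Big(1-\frac{\theta}{w(2k+1)}\Big). \tag{2}$$

Our method comes from Collevecchio [3]. If the walk is recurrent, its excursions into side branches all end, so reaching a given descendant before leaving a subtree is a ruin problem on a path. If the ruin probability decays more slowly than the tree grows, the vertices reached in this way generate a supercritical branching process, which contradicts recurrence.

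In Section 2 we set up the reduction to a path. Section 3 contains the main new step: the ruin probability decays at the exact exponential rate $1/m_c$. In Section 4 we deduce that $m_c$ is the critical branching number, and that the walk is recurrent on Galton–Watson trees with mean exactly $m_c$. Section 5 treats weights that grow like a power.

DEFINITION 1. We write $|\nu|$ for the distance from $\rho$ to $\nu$, and $\mathcal T_n$ for the set of vertices at distance $n$, called level $n$. The parent of $\nu\ne\rho$ is $\mathrm{par}(\nu)$. A cutset is a finite set $\Pi$ of vertices other than $\rho$ that meets every infinite self-avoiding path from $\rho$. The branching number, introduced in [13], is

$$\mathrm{br}(\mathcal T):=\sup\Big\{y\ge1:\ \inf_\Pi\sum_{\mu\in\Pi}y^{-|\mu|}>0\Big\}.$$

The letters $c,C$ denote positive finite constants that may depend on $w$ and may change from line to line.

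**2. Crossings along a path.** Put $a_k:=w(2k)$ and $b_k:=w(2k+1)$. By (1),

$$a_0\le b_0\le a_1\le b_1\le\cdots,\qquad \sum_k1/a_k=\sum_k1/b_k=\infty.$$

We use Rubin's construction (see [7]). A *clock with rates* $(a_k)$ is a sequence $A(j)=\sum_{k<j}\xi_k/a_k$, $j\ge0$, where the $\xi_k$ are independent exponentials with mean 1. The values $A(1),A(2),\dots$ are its *alarms*.

Give each vertex $\nu\ne\rho$ a clock $A_\nu$ with rates $(a_k)$ and a clock $B_\nu$ with rates $(b_k)$, all independent. The *list* of a vertex $u$ consists of the alarms of $A_\nu$ for all children $\nu$ of $u$, together with those of $B_u$ if $u\neq\rho$. Almost surely these alarms are distinct and form an increasing sequence tending to infinity. On its $r$th departure from $u$, the walk reads the $r$th alarm on the list. It moves to $\nu$ if the alarm belongs to $A_\nu$, and to $\mathrm{par}(u)$ if it belongs to $B_u$.

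Suppose that the walk is at $u$, and has so far left $u$ exactly $k$ times toward a child $\nu$ and $l$ times toward $\mathrm{par}(u)$. Then the two edges have been crossed $2k$ and $2l+1$ times, respectively. By the lack of memory of exponentials, the construction therefore has the law of $\mathbf X$. If a vertex is visited infinitely often, its whole list is read. Hence, a.s., either every vertex is visited infinitely often or none is.

Let $\nu\ne\rho$, and let $\nu=v_1,v_2,\dots,v_n=\mu$ be the path from $\nu$ to a descendant $\mu$. For $j\ge1$, define

$$Z_1:=j,\qquad Z_{i+1}:=\#\{k\ge1:\ A_{v_{i+1}}(k)<B_{v_i}(Z_i)\}, \tag{3}$$

and write $Z^j(\nu,\mu):=Z_n$.

LEMMA 1. *Let $H\le\infty$ be the time of the $j$th jump from $\nu$ to $\mathrm{par}(\nu)$. The number of jumps from $\mathrm{par}(\mu)$ to $\mu$ before time $H$ is at most $Z^j(\nu,\mu)$, with equality if $H<\infty$.*

PROOF. Let $N_i$ be the number of jumps from $\mathrm{par}(v_i)$ to $v_i$ before time $H$. Entrances to a subtree and exits from it alternate. So $N_1\le j$, with equality if $H<\infty$.

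Suppose that $N_i\le Z_i$. A jump from $v_i$ to $v_{i+1}$ before time $H$ occurs during one of the first $N_i$ sojourns in the subtree of $v_i$. It therefore uses an alarm smaller than $B_{v_i}(N_i)$, and $N_{i+1}\le Z_{i+1}$.

Suppose now that $H<\infty$ and $N_i=Z_i$. By time $H$ all $N_i$ sojourns have ended. The alarms read at $v_i$ are then exactly those not exceeding $B_{v_i}(Z_i)$, so $N_{i+1}=Z_{i+1}$. □

Write $(A_i,B_i)$ for the pair of clocks used in step $i$ of (3). These pairs are i.i.d. Thus $(Z_i)$ is a Markov chain, absorbed at 0 and nondecreasing in its initial value. Its law $\mathbf P_j$ does not depend on the path. Define

$$\psi(n):=\mathbf P_1(Z_n\ge1).$$

By Lemma 1, this is the probability that the reinforced walk on $\{0,\dots,n\}$, started at 0, hits $n$ before it returns to 0. Since $\psi(n)\ge\psi(n+1)\ge\mathbf P_1(Z_2\ge j)\,\mathbf P_j(Z_n\ge1)$, there are constants $C_j<\infty$ with

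$$\mathbf P_j(Z_n\ge1)\le C_j\,\psi(n)\qquad\text{for all } n. \tag{4}$$

Chains of crossing numbers go back to Kesten, Kozlov and Spitzer [9], and were developed for self-interacting walks on $\mathbb Z$ by Tóth [18, 19]. Basdevant and Singh [1, 2] used branching versions of them for excited walks and for the vertex-reinforced jump process on trees. Lemma 1 is specific to the reinforcement of edges. When discrete visits to vertices are reinforced, the side branches alter the weights along the path.

**3. The ruin problem.** For $0\le\theta<b_0$, let

$$F_j(\theta):=\prod_{k<j}\Big(1+\frac\theta{a_k}\Big)\Big(1-\frac\theta{b_k}\Big),\qquad\lambda_j(\theta):=-\log F_j(\theta).$$

For independent clocks $A$ and $B$ with rates $(a_k)$ and $(b_k)$, we have $\mathbf E[e^{\theta(B(j)-A(j))}]=1/F_j(\theta)$. By monotonicity,

$$D:=\sum_{k\ge0}\Big(\frac1{a_k}-\frac1{b_k}\Big)\le\frac1{a_0},\qquad 0\le\sum_{k\ge J}\Big(\frac1{a_k}-\frac1{b_k}\Big)\le\frac1{a_J}. \tag{5}$$

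LEMMA 2. *The limit $F(\theta):=\lim_jF_j(\theta)$ exists, so that $m_c=\sup F$. Moreover:*

(i) *If $\sum_kw(k)^{-2}=\infty$, then $m_c=1$.*

(ii) *If $\sum_kw(k)^{-2}<\infty$, then $\lambda:=-\log F$ is finite, and $\lambda_j'\to\lambda'$. The function $\lambda'$ is continuous and strictly increasing, and has a unique zero $\theta_*\in[0,b_0)$. We have $m_c=F(\theta_*)$, and $m_c>1$ if and only if $D>0$.*

PROOF. The $k$th factor of $F_j$ is positive and equals $1+\theta(1/a_k-1/b_k)-\theta^2/(a_kb_k)$. Hence

$$\log F_j(\theta)\le\theta D-\theta^2\sum_{k<j}\frac1{a_kb_k}. \tag{6}$$

By monotonicity, $\sum1/(a_kb_k)$ converges if and only if $\sum w(k)^{-2}$ does. In case (i), it follows that $F(\theta)=0$ for $\theta>0$, while $F(0)=1$.

In case (ii), the product converges absolutely, and

$$\lambda_j'(\theta)=\sum_{k<j}\Big(\frac1{b_k-\theta}-\frac1{a_k+\theta}\Big)=\sum_{k<j}\frac{2\theta-(b_k-a_k)}{(a_k+\theta)(b_k-\theta)}$$

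converges locally uniformly on $[0,b_0)$. Each term is strictly increasing in $\theta$, and the first tends to infinity as $\theta\uparrow b_0$. Since $\lambda(0)=0$ and $\lambda'(0)=-D\le0$, the claims follow. □

When $\sum w(k)^{-2}=\infty$, the decay of $\psi$ is governed by the following quantities. For integers $n\ge1$, let

$$J_n:=\min\Big\{j:\ \sum_{k<j}1/a_k\ge n\Big\},\qquad v(n):=\sum_{k<J_n}b_k^{-2}.$$

In that case $v(n)$ increases to infinity.

LEMMA 3. (i) *If $m_c>1$, then $\sum_nm_c^{\,n}\,\psi(n)<\infty$.*

(ii) *If $\sum_kw(k)^{-2}=\infty$ and $D>0$, then $\psi(n+1)\le(n+1)e^{-cn/v(n)}$ for all large $n$.*

PROOF. We read the path backward. For a pair of clocks $(A,B)$ and $y\ge1$, let

$$R(y):=\min\{l\ge1:\ B(l)>A(y)\}.$$

If $R_i$ is built from $(A_i,B_i)$, then $Z_{i+1}\ge y$ if and only if $Z_i\ge R_i(y)$. Thus $Z_{n+1}\ge1$ if and only if $Z_1\ge R_1\circ\cdots\circ R_n(1)$. Let $(Y_i)$ be the Markov chain obtained by applying i.i.d. copies of $R$ to $Y_0=1$. Then

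$$\psi(n+1)=\mathbf P(Y_n=1).$$

Fix $\theta\in(0,b_0)$. For $y\ge1$, put

$$\varphi(y):=\prod_{k<y}\Big(1+\frac\theta{a_k}\Big),\qquad g(y):=\prod_{k<y-1}\Big(1-\frac\theta{b_k}\Big),\qquad r(y):=\frac1{\varphi(y)g(y)}.$$

Let $N(t)$ be the number of alarms of $B$ in $[0,t]$. This is a nonexplosive birth process with rates $b_k$. The bounded function $G(k):=g(k+1)$ satisfies $b_k(G(k+1)-G(k))=-\theta G(k)$. Dynkin's formula gives $\mathbf E[G(N(t))]=e^{-\theta t}$. Since $R(y)=1+N(A(y))$, we obtain

$$\mathbf E[g(R(y))]=\mathbf E[e^{-\theta A(y)}]=1/\varphi(y)=r(y)g(y). \tag{7}$$

The advantage of the backward chain is that $r$ is monotone. Indeed, $a_y\ge b_{y-1}$ gives

$$\frac{r(y)}{r(y+1)}=\Big(1-\frac\theta{b_{y-1}}\Big)\Big(1+\frac\theta{a_y}\Big)\le1-\frac{\theta^2}{b_{y-1}^2}<1.$$

Also $1/r(y)=F_y(\theta)/(1-\theta/b_{y-1})\ge F_y(\theta)$. Therefore

$$r(y)<r(J)\le1/F_J(\theta)\qquad\text{for all } y<J. \tag{8}$$

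(i) By Lemma 2 we have $\theta_*>0$. Take $\theta=\theta_*$. Letting $J\to\infty$ in (8) gives $m_cr(y)\le1$ for every $y$. As $r(1)<r(2)$, we also have $m_cr(1)<1$. Set $u_n:=m_c^{\,n}\mathbf E[g(Y_n)]$. By (7) and $g(1)=1$,

$$u_{n+1}\le u_n-(1-m_cr(1))\,m_c^{\,n}\,\mathbf P(Y_n=1).$$

Since $u_0=1$ and $u_n\ge0$, summing over $n$ proves (i).

(ii) Let $n$ be large. Take $J=J_n$ and $\theta=D/(12v(n))$. We may assume that

$$\theta\le a_0/2,\qquad a_0^{-2}\le v(n),\qquad\sum_{k<J}(1/a_k-1/b_k)\ge D/2.$$

Then $\sum_{k<J}(a_k^{-2}+b_k^{-2})\le a_0^{-2}+2v(n)\le3v(n)$. Using $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, we get

$$\log F_J(\theta)\ge\theta D/2-3\theta^2v(n)=\theta D/4,\qquad\log\varphi(J)\ge\theta n/2.$$

By (7) and (8), $\mathbf E[g(R(y))]$ is at most $e^{-\theta D/4}g(y)$ if $y\le J$, and at most $1/\varphi(J)$ if $y>J$. Hence

$$\mathbf E[g(Y_{i+1})]\le e^{-\theta D/4}\,\mathbf E[g(Y_i)]+e^{-\theta n/2}.$$

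Iterating, $\psi(n+1)\le\mathbf E[g(Y_n)]\le e^{-n\theta D/4}+ne^{-\theta n/2}$. □

For the lower bound we change the rates of the clocks so that the chain $(Z_i)$ is no longer pushed toward 0. The next lemma shows that it then survives with at least polynomial probability.

LEMMA 4. *Suppose that under $\mathbf Q$ the clocks are independent, every $A_i$ has rates $(\tilde a_k)$, and $B_i$ has rates $(\tilde b_{i,k})$. Suppose that all rates are at least $\kappa>0$ and that $\sum1/\tilde a_k=\infty$. Put*

$$s(j):=\sum_{k<j}1/\tilde a_k,\qquad d_i(j):=\sum_{k<j}1/\tilde b_{i,k}-s(j).$$

*Assume that $d_i(j)\le K<\infty$ for all $i,j$, and that there are numbers $\ell_i\ge0$ with*

$$d_i(j)\ge\ell_{i+1}-\ell_i\qquad\text{whenever } s(j)>\ell_i.$$

*If the chain starts from a value $j_0$ with $s(j_0)>\ell_1$, then $\mathbf Q(Z_n\ge1)\ge c\,n^{-2}$, with $c>0$ independent of $n$.*

PROOF. Let $N(t)$ count the alarms of $A_i$ in $[0,t]$. The process $s(N(t))-t$ is a martingale with predictable quadratic variation $\int_0^tdu/\tilde a_{N(u)}\le t/\kappa$.

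Put $S_i:=s(Z_i)$. Given $Z_i=j$, we have $S_{i+1}=s(N(B_i(j)))$. Here $B_i(j)$ is independent of $N$, has mean $s(j)+d_i(j)$, and has variance at most $1/\kappa$ times its mean. It follows that

$$\mathbf E_{\mathbf Q}[S_{i+1}\mid Z_i]=S_i+d_i(Z_i),\qquad\mathrm{Var}_{\mathbf Q}(S_{i+1}\mid Z_i)\le\frac2\kappa(S_i+K).$$

By induction, $\mathbf E_{\mathbf Q}[S_n]=O(n)$ and $\mathbf E_{\mathbf Q}[S_n^2]=O(n^2)$.

Let $\tau:=\inf\{i:S_i\le\ell_i\}$. The process $S_i-\ell_i$, stopped at $\tau$, is a submartingale. Its value at time $n$ is nonpositive on $\{\tau\le n\}$ and at most $S_n$ otherwise. Since $S_n=0$ when $Z_n=0$, the Cauchy–Schwarz inequality gives

$$0<s(j_0)-\ell_1\le\mathbf E_{\mathbf Q}[S_n]\le\big(\mathbf E_{\mathbf Q}[S_n^2]\,\mathbf Q(Z_n\ge1)\big)^{1/2}.\qquad\square$$

LEMMA 5. (i) *We have $\liminf_n\psi(n)^{1/n}\ge1/m_c$.*

(ii) *If $\sum_kw(k)^{-2}=\infty$, then $\psi(n)\ge c\,n^{-4}\exp\{-C\sum_{i\le n}1/v(i)\}$.*

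PROOF. Suppose that $\mathbf Q$ satisfies the assumptions of Lemma 4. Let $L_n$ be its density with respect to $\mathbf P$ on the first $n-1$ pairs of clocks. For $q>1$, Hölder's inequality and (4) give

$$C_{j_0}\psi(n)\ge\mathbf P_{j_0}(Z_n\ge1)\ge(c\,n^{-2})^{q/(q-1)}\,\big(\mathbf E[L_n^q]\big)^{-1/(q-1)}. \tag{9}$$

We begin with (ii). Let $K_0:=1+1/a_0$, and fix an integer $i_0\ge1$ with $K_0/v(i_0)\le b_0/4$. Put

$$\ell_i:=i+i_0,\qquad\theta_i:=K_0/v(\ell_i).$$

In step $i$, replace $b_k$ by $b_k-\theta_i$ for $k<J_{\ell_i}$, and leave all other rates unchanged. We have

$$\frac{\theta_i}{b_k^2}\le\frac1{b_k-\theta_i}-\frac1{b_k}\le\frac{2\theta_i}{b_k^2}.$$

Thus $d_i(j)\le2K_0$ for all $j$. If $s(j)>\ell_i$, then $j\ge J_{\ell_i}$, and (5) gives $d_i(j)\ge K_0-D\ge1=\ell_{i+1}-\ell_i$. So Lemma 4 applies with any sufficiently large $j_0$.

The density of an exponential of rate $b-\theta$ with respect to one of rate $b$ has second moment $1+\theta^2/(b(b-2\theta))$. This is at most $e^{2\theta^2/b^2}$ when $\theta\le b/4$. Hence

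$$\mathbf E[L_n^2]\le\exp\Big\{2\sum_{i<n}\theta_i^2\,v(\ell_i)\Big\}\le\exp\Big\{2K_0^2\sum_{i<n}1/v(i)\Big\},$$

and (9) with $q=2$ proves (ii). Since $v(i)\to\infty$, this also proves (i) when $\sum w(k)^{-2}=\infty$.

Now suppose that $\sum w(k)^{-2}<\infty$. Fix $\theta\in(\theta_*,b_0)$ and $q>1$ with $q\theta<b_0$. As $\lambda'(\theta)>0$ and $a_J\to\infty$, we have $\lambda_J'(\theta)\ge1/a_J$ for all large $J$. For such $J$, and in every step, replace $a_k$ by $a_k+\theta$ and $b_k$ by $b_k-\theta$ for $k<J$.

By (5), the function $d_i(j)$ is bounded, and

$$d_i(j)\ge\lambda_J'(\theta)-1/a_J\ge0\qquad\text{for } j\ge J.$$

So Lemma 4 applies with $\ell_i=s(J)$ and $j_0=J+1$. The density of one modified pair of clocks is $\exp\{\theta(B(J)-A(J))-\lambda_J(\theta)\}$, and its $q$th moment is $\exp\{\lambda_J(q\theta)-q\lambda_J(\theta)\}$. By (9),

$$\liminf_n\frac{\log\psi(n)}n\ge-\frac{\lambda_J(q\theta)-q\lambda_J(\theta)}{q-1}.$$

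Let $J\to\infty$ and then $q\downarrow1$. The right-hand side tends to $\lambda(\theta)-\theta\lambda'(\theta)$. As $\theta\downarrow\theta_*$, this tends to $\lambda(\theta_*)=-\log m_c$. □

The change of measure in the last step is Cramér's, applied to the limit of $B(j)-A(j)$. It produces a lower bound from trajectories that cross each edge many times. Lemma 3 shows that no other trajectories achieve a better exponential rate.

**4. Trees of exponential growth.** We first turn estimates on $\psi$ into criteria on an arbitrary tree.

LEMMA 6. (i) *If $\inf_\Pi\sum_{\mu\in\Pi}\psi(|\mu|)=0$, then $\mathbf X$ is recurrent.*

(ii) *Let $1=n_0<n_1<\cdots$ be integers, and put $P_k:=\prod_{i<k}\psi(n_{i+1}-n_i+1)$. Suppose that a positive function $\gamma$ satisfies*

$$\inf_\Pi\sum_{\mu\in\Pi}\gamma(|\mu|)>0\qquad\text{and}\qquad\sum_{k\ge0}\frac{\gamma(n_k)}{P_{k+1}}<\infty.$$

*Then $\mathbf X$ is transient.*

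PROOF. (i) Fix $j\ge1$ and a cutset $\Pi$. If the walk returns to $\rho$ fewer than $j$ times, its range is infinite, so it visits some $\mu\in\Pi$. Let $\nu$ be the ancestor of $\mu$ at level 1. Lemma 1, with $H=\infty$, gives $Z^j(\nu,\mu)\ge1$. By (4), the probability of fewer than $j$ returns is at most $C_j\sum_{\mu\in\Pi}\psi(|\mu|)$. Taking the infimum over $\Pi$ shows that it is zero.

(ii) Let $\mu$ be at level $n_{k+1}$, and let $\nu$ be its ancestor at level $n_k$. Call $\mu$ *open* if $Z^1(\nu,\mu)\ge1$. This event has probability $\psi(n_{k+1}-n_k+1)$. It depends only on the lists of the vertices in the subtree of $\nu$ at levels $n_k,\dots,n_{k+1}-1$. Thus the families of such events belonging to different vertices $\nu$ are independent.

Let $E$ be the event that some ray from $\rho$ has an open vertex at level $n_k$ for all large $k$. We claim that, on $E$, a.s. no vertex is visited infinitely often. Otherwise every vertex is visited infinitely often, and the first sojourn in every subtree is finite. Let $\nu_k$ be the vertex of the ray at level $n_k$. By the equality in Lemma 1, for all large $k$ the first sojourn in the subtree of $\nu_k$ contains the first visit to $\nu_{k+1}$. It then contains the whole first sojourn in the subtree of $\nu_{k+1}$. So a finite sojourn contains visits to infinitely many vertices, which is impossible.

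It remains to show that $\mathbf P(E)=1$. The event $E$ does not depend on the lists of any finite set of levels. By Kolmogorov's zero–one law, it suffices to prove that $\mathbf P(E)>0$.

Color the vertices of level 1 white. Color a vertex of level $n_{k+1}$ white if it is open and its ancestor at level $n_k$ is white. A vertex of level $n_k$ is then white with probability $P_k$. By the max-flow min-cut theorem ([15], Theorem 3.1), there is a unit flow $I$ from $\rho$ to infinity with $I(\nu)\le C\gamma(|\nu|)$. This means that $I\ge0$, that $I(\nu)$ is the sum of $I$ over the children of $\nu$, and that $I$ sums to 1 on each level. Define

$$W_K:=P_K^{-1}\sum_{|\mu|=n_K}I(\mu)\,\mathbf 1_{\{\mu\text{ is white}\}},$$

so that $\mathbf E[W_K]=1$.

Consider two vertices of level $n_K$. If their ancestors at level 1 differ, their colors are independent. Otherwise, let $k\le K$ be the largest index for which they share an ancestor at level $n_k$. If $k<K$, both are white with probability at most $P_{k+1}(P_K/P_{k+1})^2=P_K^2/P_{k+1}$. The bound $P_K^2/P_{k+1}$ also holds for $k=K$. Hence

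$$\mathbf E[W_K^2]\le1+\sum_{k\le K}\frac1{P_{k+1}}\sum_{|\nu|=n_k}I(\nu)^2\le1+C\sum_{k\ge0}\frac{\gamma(n_k)}{P_{k+1}}.$$

Thus $\mathbf P(W_K>0)\ge1/\mathbf E[W_K^2]$ is bounded away from zero. With positive probability there are white vertices at every level $n_K$, and then $E$ occurs by König's lemma. □

THEOREM 1. *Let $w$ satisfy* (1), *and let $\mathcal T$ be an infinite, locally finite tree. The edge-reinforced random walk on $\mathcal T$ is:*

(i) *transient if $\mathrm{br}(\mathcal T)>m_c$, and*

(ii) *recurrent if $\mathrm{br}(\mathcal T)<m_c$.*

*Moreover, $m_c>1$ if and only if $\sum_kw(k)^{-2}<\infty$ and $w(2k)<w(2k+1)$ for some $k$.*

PROOF. (i) Choose $m_c<x<y<\mathrm{br}(\mathcal T)$. By Lemma 5(i), there is $h\ge1$ with $\psi(h+1)\ge x^{-h}$. Apply Lemma 6(ii) with $n_k=1+kh$ and $\gamma(n)=y^{-n}$. The series converges because $P_{k+1}\ge x^{-(k+1)h}$.

(ii) Here $m_c>1$, so Lemma 3(i) gives $\psi(n)\le Cm_c^{-n}$. By the definition of the branching number, $\inf_\Pi\sum_{\mu\in\Pi}m_c^{-|\mu|}=0$. Now apply Lemma 6(i).

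The last assertion is contained in Lemma 2. □

THEOREM 2. *Let $w$ satisfy* (1), *and let $\mathcal G$ be a Galton–Watson tree with offspring mean $1<m<\infty$. For almost every infinite realization of $\mathcal G$, the walk is transient if $m>m_c$ and recurrent if $m\le m_c$.*

PROOF. Lyons [13] proved that $\mathrm{br}(\mathcal G)=m$ a.s. on the event that $\mathcal G$ is infinite. The first assertion therefore follows from Theorem 1.

If $m\le m_c$, then $m_c>1$, and Lemma 3(i) gives $\mathbf E[|\mathcal G_n|]\,\psi(n)=m^n\psi(n)\to0$. By Fatou's lemma, $\liminf_n|\mathcal G_n|\psi(n)=0$ a.s. Each level is a cutset, so Lemma 6(i) applies. □

On a Galton–Watson tree, the white vertices used for Theorem 1(i) form a branching process with mean $m^h\psi(h+1)$. This is the construction of [3]. The passage to general trees through flows and second moments follows Lyons [12] and Lyons and Pemantle [14]. Collevecchio, Kious and Sidoravicius [5] and Collevecchio, Huynh and Kious [4] developed ruin percolation further, under a quasi-independence condition on the ruin events. That condition is not needed here.

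The classical cases are contained in (2). For bounded $w$, and in particular for the once-reinforced walk, we have $m_c=1$. For $w(k)=1+\Delta k$, put $x=1/(2\Delta)$ and $u=\theta/(2\Delta)$. Then

$$F(\theta)=\frac{\Gamma(x)\Gamma(x+\frac12)}{\Gamma(x+u)\Gamma(x+\frac12-u)},\qquad m_c=\frac{\Gamma(x)\Gamma(x+\frac12)}{\Gamma(x+\frac14)^2}.$$

The equation $m_c=2$ gives Pemantle's value $\Delta\approx4.29$ for the binary tree.

REMARK. The proof of Lemma 3 shows that $F(\theta)\le1/r(1)=1+\theta/a_0$, so $m_c\le1+w(1)/w(0)$. Thus no weight function satisfying (1) makes the walk recurrent on all regular trees. Note also that $m_c=1$ whenever $w(2k)=w(2k+1)$ for all $k$, even if $w$ grows like $k\log k$.

**5. Power weights.** We now consider the family that joins the once-reinforced walk to the linearly reinforced one.

THEOREM 3. *Let $w(k)=1+\Delta k^\alpha$, with $\Delta>0$ and $0<\alpha\le1$. Let $\mathcal G$ be as in Theorem 2, conditioned to be infinite.*

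(i) *If $\alpha\le1/2$, the walk is transient for every $\Delta$.*

(ii) *If $\alpha>1/2$, there is $\Delta_c\in(0,\infty)$ such that the walk is transient for $\Delta<\Delta_c$ and recurrent for $\Delta\ge\Delta_c$.*

PROOF. In case (i) we have $m_c=1$, and Theorem 2 applies.

For (ii), note that multiplying $w$ by a constant does not change $m_c$. So we may take $w(k)=x+k^\alpha$, with $x=1/\Delta$. It suffices to show that $m_c$ decreases continuously and strictly from $\infty$ to 1 as $x$ runs over $(0,\infty)$.

Maximizing (6) over $\theta$ and using $D\le1/x$, we get

$$\log m_c\le\Big(4\sum_k\frac{x^2}{a_kb_k}\Big)^{-1},$$

which tends to 0 as $x\to\infty$. For $\theta=1/2$, the first factor of $F$ tends to infinity as $x\to0$. For $k\ge1$, the $k$th factor is at least $1-(2k)^{-2\alpha}/4$. Hence $m_c\to\infty$ as $x\to0$.

The function $\log F$ is smooth in $(x,\theta)$, with negative second derivative in $\theta$. By the implicit function theorem, $\theta_*>0$ is differentiable in $x$. Put

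$$\delta_k:=b_k-a_k,\qquad e_k:=\frac1{a_k}+\frac1{b_k},\qquad p_k:=\frac1{(a_k+\theta_*)(b_k-\theta_*)}.$$

The equation $\lambda'(\theta_*)=0$ and differentiation in $x$ give

$$\sum_kp_k(\delta_k-2\theta_*)=0,\qquad\frac d{dx}\log m_c=-\theta_*\sum_kp_ke_k(\delta_k-\theta_*).$$

Both $(\delta_k)$ and $(e_k)$ are nonincreasing. By the first identity, there is $k_0$ such that $\delta_k-2\theta_*$ is nonnegative for $k\le k_0$ and nonpositive for $k>k_0$. Therefore

$$\sum_kp_ke_k(\delta_k-2\theta_*)=\sum_kp_k(e_k-e_{k_0})(\delta_k-2\theta_*)\ge0.$$

As $\theta_*>0$, the derivative of $\log m_c$ is strictly negative. □

For $\alpha\le1/2$ the transition takes place on trees of subexponential growth. Define

$$\Phi(n):=n^{\alpha/(1-\alpha)}\quad\text{if } 0<\alpha<1/2,\qquad\Phi(n):=\frac n{\log(n+1)}\quad\text{if }\alpha=1/2.$$

THEOREM 4. *Let $0<\alpha\le1/2$. Suppose that $w$ is nondecreasing, that $w(k)/k^\alpha$ is bounded away from zero and infinity for $k\ge1$, and that $w(2k)<w(2k+1)$ for some $k$. There are constants $c_1,c_2\in(0,\infty)$, depending only on $w$, such that the walk on any infinite, locally finite tree is:*

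(i) *transient if $\inf_\Pi\sum_{\mu\in\Pi}e^{-c_2\Phi(|\mu|)}>0$, and*

(ii) *recurrent if $\inf_\Pi\sum_{\mu\in\Pi}e^{-c_1\Phi(|\mu|)}=0$.*

PROOF. Here $J_n$ is of order $n^{1/(1-\alpha)}$. So $v(n)$ is of order $n^{(1-2\alpha)/(1-\alpha)}$ if $\alpha<1/2$, and of order $\log(n+1)$ if $\alpha=1/2$. In both cases $n/v(n)$ and $\sum_{i\le n}1/v(i)$ are of order $\Phi(n)$. Lemmas 3(ii) and 5(ii) give, for all $n\ge1$,

$$\psi(n)\le Ce^{-c_1\Phi(n)},\qquad\psi(n+1)\ge e^{-C\Phi(n)}.$$

Part (ii) follows from Lemma 6(i).

For (i), take $n_k=2^k$. Since $\sum_{i\le k}\Phi(2^i)\le C\Phi(2^k)$, we have $P_{k+1}\ge e^{-c_3\Phi(2^k)}$ for some $c_3<\infty$. Lemma 6(ii) then applies with $\gamma=e^{-c_2\Phi}$ and $c_2=c_3+1$. □

For example, let $\alpha<1/2$, and consider a spherically symmetric tree with $|\mathcal T_n|=\exp(n^{\beta+o(1)})$. The walk is transient if $\beta>\alpha/(1-\alpha)$ and recurrent if $\beta<\alpha/(1-\alpha)$. For the once-reinforced walk, which corresponds to $\alpha=0$, the critical growth is polynomial, as shown in [5, 10].

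We have not determined the sharp constant in Theorem 4, nor the behavior on an arbitrary tree with $\mathrm{br}(\mathcal T)=m_c$. Our arguments do not apply to graphs with cycles.
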